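\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[shortlabels]{enumitem}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\fp}{fp}
\DeclareMathOperator{\cross}{cr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hh}{\mathcal{H}^1}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\title{Renormalized volume is a knot energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Singular Yamabe problem, renormalized volume, knot energy, M\"obius energy, Hopf link}
\subjclass[2020]{Primary: 53C18, 57K10; Secondary: 49Q10, 35J61}

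\begin{document}
\begin{abstract}
Given a smooth knot or link in the three-sphere, Kushtagi and McKeown define a conformal invariant $V$ by renormalizing the volume of the singular Yamabe metric on its complement. They ask how it is related to other conformal energies. We prove that for knots $C^{-1}E^{3/4}-C\le V\le CE$, where $E$ is the M\"obius energy, and that both exponents are sharp. In particular, $V$ bounds the crossing number. We then prove that every prime knot type contains a $C^\infty$ knot minimizing $V$. Finally, we show that among nonsplit two-component links, $V$ is minimized exactly by the M\"obius images of the standard Hopf link.
\end{abstract}
\maketitle

\section{Introduction}
Suppose that $K$ is a smooth knot or link in the round sphere $(\Sp^3,g)$. Its complement carries exactly one complete metric $g^+=u^{-2}g$ of scalar curvature $-2$, the \emph{singular Yamabe metric} \cite{ln,am,maz}. Write $t$ for the distance to $K$ and $|K|$ for its length. Kushtagi and McKeown \cite{km} proved that the constant term in the expansion
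\begin{equation}\label{vdef}
\vol_{g^+}(\{t>\eps\})=2\pi|K|\eps^{-1}+V(K)+o(1)
\end{equation}
is a conformal invariant; it is $V_{1,2}$ in their notation. In this paper we show that $V$ is a knot energy: it is bounded below, it blows up as a knot approaches a self-intersection, and it controls the knot type. We then solve the minimization problem for $V$ in prime knot types and among nonsplit two-component links.

Volume renormalization for singular Yamabe metrics began with Graham \cite{gr} and Gover and Waldron \cite{gw}. There the singular set is the boundary of the manifold, and the constant term is in general not invariant. The invariance found in \cite{km} holds for odd-dimensional singular sets in the interior. That paper computes $V=-4\pi^2$ for a round circle, likens $V$ to the writhe, and asks for a better understanding of $V$ and of its relation to other conformal energies. The difficulty is that $V$ is what remains of a divergent integral, whose integrand depends on $K$ through a global nonlinear problem.

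The best understood conformal energy of knots is O'Hara's \emph{M\"obius energy} \cite{oh}. For $K\subset\R^3$ with intrinsic distance $d_K$, it is
\[
E(K)=\iint_{K\times K}\left(\frac1{|x-y|^2}-\frac1{d_K(x,y)^2}\right)ds_x\,ds_y .
\]
Freedman, He, and Wang \cite{fhw} proved that $E$ is M\"obius invariant, that $E\ge4+2\pi\cross(K)$, where $\cross$ is the crossing number of the knot type, and that $E$ has a minimizer in each prime knot type. He \cite{he} proved that the minimizers are smooth. The conjecture of \cite{fhw} that the standard Hopf link minimizes the corresponding cross energy among nonsplit links was proved by Agol, Marques, and Neves \cite{amn}, using min-max theory. Curves of finite M\"obius energy are characterized in \cite{bl,bi}, and for plane curves $E$ is compared with the Loewner energy in \cite{mw}.

Our first result answers the question of \cite{km}.

\begin{theorem}\label{compthm}
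There is an absolute constant $C$ such that every smooth knot satisfies
\[
C^{-1}E(K)^{3/4}-C\le V(K)\le C\,E(K).
\]
Neither of the exponents $3/4$ and $1$ can be improved.
\end{theorem}

\begin{corollary}\label{crosscor}
We have $V(K)\ge C^{-1}\cross(K)^{3/4}-C$, and the exponent is sharp. In particular, only finitely many knot types occur below any given value of $V$.
\end{corollary}

We now state our main result.

\begin{theorem}\label{minthm}
Every prime knot type contains a $C^\infty$ knot that minimizes $V$ among all smooth knots of that type.
\end{theorem}

By the variation formula of \cite{km}, these knots solve an overdetermined singular Yamabe problem: on each normal circle, the first harmonic of the coefficient of $t^3$ in $u$ vanishes. This harmonic is not locally determined, so Theorem \ref{minthm} is an existence and regularity theorem for a free boundary problem in codimension two. We do not treat composite knots.

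For links we can identify the minimizer. The \emph{standard Hopf link} $L_0$ is the union of the unit circles in two orthogonal planes of $\R^4$.

\begin{theorem}\label{hopfthm}
Suppose that $L\subset\Sp^3$ is a smooth two-component link whose components cannot be separated by a round two-sphere; for example, any nonsplit link. Then $V(L)\ge V(L_0)$, with equality if and only if $L$ is a M\"obius image of $L_0$.
\end{theorem}

We describe the idea behind the first two theorems. Write $g^+=u^{-2}dx^2$ on $\R^3$. If $K$ is a line, then $u$ is the distance to it, and so $|\nabla u|=1$. For a general knot we prove a monotonicity formula on the level sets of $u$, which shows that $V$ controls the convergent integral $\int(|\nabla u|^2-1)^2u^{-3}dx$ near $K$. The equation upgrades this to control of $\int|\nabla^3(u^2)|^2u^{-1}dx$. Along $K$, the Hessian of $u^2/2$ is the projection onto the normal plane, so the last integral controls the oscillation of the tangent line at all scales. This gives Theorem \ref{compthm}. Monotonicity also makes $V$ lower semicontinuous. Comparing the limit of a minimizing sequence with its own smoothings gains a small amount of regularity, and the inverse function theorem gives the rest.

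Several of our tools have precedents. The combination of Bochner's formula with Gauss--Bonnet on level sets follows Stern \cite{st}. That the oscillation of the gradient of a regularized distance detects flatness is an idea of David, Engelstein, and Mayboroda \cite{dem}. The numbers $\beta_i$ in section \ref{compsec} are variants of those of Jones \cite{jo}, which Bishop \cite{bi} related to $E$. The normalization of prime knots is adapted from \cite{fhw}, and the use of translations to prove smoothness from Angenent \cite{an}. Theorem \ref{hopfthm} combines the method of interior parallels \cite{pw} with the Hotelling--Naiman tube inequality \cite{js}.

In section \ref{prelimsec} we collect estimates for $u$. Section \ref{flatsec} relates $|\nabla u|$ to the geometry of $K$, and section \ref{volsec} contains the monotonicity formula. We prove the inequalities of Theorem \ref{compthm} in section \ref{compsec}, Theorem \ref{minthm} in sections \ref{existsec} and \ref{smoothsec}, and Theorem \ref{hopfthm} in section \ref{hopfsec}. Section \ref{calcsec} shows that the exponents are sharp.

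\section{Preliminaries}\label{prelimsec}
Except in section \ref{hopfsec}, we work in $\R^3=\Sp^3\setminus\{\infty\}$ with $\infty\notin K$, and we scale so that $1\le\diam K\le3$. The scalar curvature of $u^{-2}dx^2$ is $R[u]=4u\Delta u-6|\nabla u|^2$. With $U=u^{-1/2}$, the equation $R[u]=-2$ reads
\begin{equation}\label{pde}
2u\Delta u=3|\nabla u|^2-1,\qquad\text{or equivalently}\qquad\Delta U=\tfrac14U^5.
\end{equation}
The distance $d_\ell$ to a line $\ell$ is a solution. We write $dV=u^{-3}dx$.

For smooth $K$, the function $u$ is polyhomogeneous \cite{maz}; see also \cite{km}. Its first two coefficients are found by substitution. For some $\delta>0$,
\begin{equation}\label{expand}
u=t\left(1-\tfrac12t\langle\kappa,\omega\rangle+O(t^{1+\delta})\right),
\end{equation}
where $\kappa$ is the curvature vector and $\omega$ is the unit normal direction. The expansion may be differentiated. The area element of $\{t=\eps\}$ is $\eps(1-\eps\langle\kappa,\omega\rangle+O(\eps^2))\,ds\,d\omega$. Both statements also hold with the round metric as background. Terms linear in $\omega$ integrate to zero.

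We call a rectifiable Jordan curve $K$ \emph{admissible} if (\ref{pde}) has a positive solution on $\R^3\setminus K$ such that $g^+=u^{-2}dx^2$ extends smoothly over $\infty$ and $u/t$ is bounded above and below near $K$. Smooth knots are admissible.

\begin{lemma}\label{boundlem}
Let $K$ be admissible. Then $u\ge t/(2\sqrt3)$ everywhere, $U\le C/t$ where $t\ge1$, and $|\nabla^ju|\le C_jt^{1-j}$ for all $j\ge0$ where $t\le5$. The constants are absolute.
\end{lemma}
\begin{proof}
The function $(r^2-|z-x|^2)/(2\sqrt3r)$ solves (\ref{pde}) on $B(x,r)$. The maximum principle gives the first bound. The second follows because $U$ is subharmonic and tends to zero at infinity.

By interior estimates, it remains to show that $u\le Ct$ where $t\le10$. Rescale so that $t(x)=1$. Then $K\cap B(x,2)$ contains an arc of diameter at least $1/20$. Project this arc to a line and lift Lebesgue measure. This gives a measure $\mathfrak m$ on the arc, of mass at least $1/20$, with $\mathfrak m(B(z,r))\le2r$ for all balls. Its Newtonian potential $\varphi$ satisfies $\varphi\le C\log(2+1/t)$. By H\"older's inequality and the boundedness of $\int|z-y|^{-\theta}d\mathfrak m(y)$ for $\theta<1$, it also satisfies $\|\varphi\|_{L^p}\le C_p$ for $3<p<\infty$. So the Newtonian potential $\psi$ of $\varphi^5$ is at most $C$. The function $U_1=\eps\varphi-\frac14\eps^5\psi$ has $\Delta U_1=\frac14(\eps\varphi)^5\ge\frac14U_1^5$ off $K$. Hence $U\ge U_1$, and $U(x)\ge C^{-1}\eps-C\eps^5$. Take $\eps$ small.
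\end{proof}

Let $B_x=B(x,t(x)/10)$, and let $\lambda B_x$ be the concentric ball with $\lambda$ times the radius. Set
\[
|F|_k(x)=\sum_{j\le k}t(x)^j\sup_{B_x}|\nabla^jF| .
\]
Suppose that $u_1,u_2$ solve (\ref{pde}) on $2B_x$ and are comparable to $t$ there. Then $U_1-U_2$ solves a linear equation, and therefore
\begin{equation}\label{interior}
|u_1/u_2-1|_k(x)^2\le C_k\int_{2B_x}(u_1/u_2-1)^2\,t^{-3}dz .
\end{equation}

\begin{lemma}\label{stablem}
Let $K$ be admissible. Suppose that $u_0^{-2}dx^2$ is a smooth metric on $\Sp^3\setminus K$ of bounded scalar curvature, with $\Lambda^{-1}\le u_0/u\le\Lambda$. There are $\sigma_0,C>0$, depending only on $\Lambda$, such that
\[
\int w^2(u/u_0-1)^2dV\le C\int w^2(R[u_0]+2)^2dV
\]
for every positive function $w$ with $|d\log w|_{g^+}\le\sigma_0$. In particular, $u$ is determined by $K$.
\end{lemma}
\begin{proof}
Put $1+\eta=(u/u_0)^{1/2}$. The conformal change formula gives
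\[
-\Delta_{g^+}\eta+h\eta=F,\qquad h=\frac{(1+\eta)((1+\eta)^4-1)}{4\eta},
\]
where $F=\frac18(R[u_0]+2)(1+\eta)^5$. Here $h\ge C^{-1}$. Regard this as a linear equation, and solve it with zero boundary values on an exhaustion. The solutions $\eta_k$ are uniformly bounded, and
\[
\int|d(w\eta_k)|^2+(h-|d\log w|^2)w^2\eta_k^2\,dV=\int w^2F\eta_k\,dV .
\]
So they satisfy the desired estimate, and so does a subsequential limit. The metric $g^+$ is complete with bounded curvature. By the Omori--Yau principle, the linear equation has only one bounded solution. The limit is therefore $\eta$.
\end{proof}

\noindent\textbf{Conventions.} Through section \ref{compsec}, the letter $C$ denotes absolute constants. In sections \ref{existsec} and \ref{smoothsec}, constants may depend on the minimizing sequence. Projections are orthogonal, $\Hh$ is length measure, and smooth means $C^\infty$.

\section{Flatness}\label{flatsec}
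Let $K$ be admissible, and put
\[
q=|\nabla u|,\qquad\nu=\nabla u/q,\qquad P=q^2-1,\qquad v=\tfrac12u^2,\qquad A=\nabla^2v .
\]
We extend $v$ by zero on $K$. Then $v$ is $C^{1,1}$ and $\nabla v=0$ on $K$. On $\{0<t<1\}$ we define
\[
b=|P|_3,\qquad d\mu=b^2t^{-3}dx,
\]
and we write $|\mu|$ for the total mass. Lemma \ref{boundlem} gives $b\le C$. For smooth knots $b=O(t)$, so $|\mu|<\infty$.

By the \emph{jet} of $u$ we mean $(\nabla u,u\nabla^2u,u^2\nabla^3u,\dots)$, truncated at a fixed high order. Let $\mathcal I_k$ be the set of expressions $\sum_{i\le k}a_i\cdot u^i\nabla^iP$, where the $a_i$ are universal smooth functions of the jet.

\begin{lemma}\label{pointlem}
Where $b$ is small, $u\nabla A\in\mathcal I_3$. On all of $\{t<1\}$, we have $t|\nabla A|\le Cb$, and $A$ is within $Cb$ of a projection of rank two.
\end{lemma}
\begin{proof}
The two estimates follow from Lemma \ref{boundlem} unless $b$ is small, so assume that it is. We have $\tr A=2+\frac52P$ by (\ref{pde}). Differentiating $|\nabla v|^2=2v(1+P)$, and then taking the divergence, gives
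\begin{equation}\label{eik}
A\nabla v=\nabla v+\nabla(vP),\qquad|A|^2+\nabla v\cdot\nabla\tr A=\tr A+\Delta(vP).
\end{equation}
Thus, modulo $\mathcal I_2$, we have $A\nu\equiv\nu$ and $\tr A\equiv|A|^2\equiv2$. The compression of $A$ to $\nu^\perp$ then has trace $\equiv1$ and determinant $\equiv0$. By Cayley--Hamilton, $A^2-A\in\mathcal I_2$. So the eigenvalues $\lambda_i$ of $A$ are within $Cb$ of $1,1,0$.

Now differentiate $A^2-A$. In an eigenbasis, the result is $(\lambda_i+\lambda_j-1)v_{ijk}$. Among any three indices, two have eigenvalues that are both near $0$ or both near $1$. Hence this linear function of the symmetric tensor $v_{ijk}$ is injective, and it has a left inverse depending smoothly on $A$. It follows that $u\nabla A\in\mathcal I_3$.
\end{proof}

\begin{lemma}\label{interplem}
If $t(x)\le1/2$, then $|P|_k(x)^2\le C_k\mu(4B_x)$. If also $\mu(4B_x)$ is small, then $|u/d_\ell-1|_k(x)^2\le C_k\mu(4B_x)$ for some line $\ell$.

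If $|\mu|<\infty$, then $b\to0$ uniformly as $t\to0$, and for $\rho\le1/4$,
\begin{equation}\label{interp}
\mu(t<\rho)\le\mu(\rho\le t<2\rho)+C\int_{t<2\rho}P^2dV .
\end{equation}
\end{lemma}
\begin{proof}
Let $\eps^2=\mu(4B_x)$; for the first claim, too, we may assume it small. For $z\in2B_x$ and $j\le3$, the number $t^j|\nabla^jP|(z)$ is at most $Cb$ throughout $\frac12B_z$, and so is at most $C\eps$. By Lemma \ref{pointlem} and its proof, $A=\Pi+O(\eps)$ on $2B_x$ for a constant projection $\Pi$ of rank two. Together with (\ref{eik}), this gives
\[
\nabla v(z)=\Pi\big(z-x+\nabla v(x)\big)+O(\eps t).
\]
Hence $u=|\nabla v|/q=d_\ell+O(\eps t)$ for a line $\ell$. Now (\ref{interior}) gives the first two claims, and the first implies that $b\to0$.

Interpolating between $C^4$ and $L^2$, we get $b(x)^2\le\theta\mu(4B_x)+C_\theta\int_{B_x}P^2dV$ for every $\theta>0$. Integrate this against $t^{-3}dx$ over $\{t<\rho\}$. For small $\theta$ we may absorb $C\theta\mu(t<\rho)$ on the left, obtaining (\ref{interp}).
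\end{proof}

We turn to balls centered on the curve. For $x\in K$ and $r\le1$, set
\[
\lambda_\theta(x,r)=\int_{B(x,r)}(t/r)^\theta d\mu,\qquad\alpha=\lambda_1^{1/2},\qquad m(x,r)=\frac{\Hh(K\cap B(x,r))}r .
\]
Note that $\lambda_\theta$ decreases in $\theta$.

\begin{lemma}\label{flatlem}
Suppose $|\mu|<\infty$. There are projections $\Pi_{x,r}$ of rank two such that
\[
\fint_{B(x,r)}|A-\Pi_{x,r}|+\frac1r\sup_{z\in B(x,r)}|\nabla v(z)-\Pi_{x,r}(z-x)|\le C\alpha(x,r).
\]
\end{lemma}
\begin{proof}
Almost every line in a given direction misses $K$. So Lemma \ref{pointlem} shows that $A\in W^{1,2}(B(x,r))$, with $r^2\fint|\nabla A|^2\le C\alpha^2$. By the Sobolev--Poincar\'e inequality, $A$ is within $C\alpha$ of its mean in the averaged $L^6$ norm. Since $\fint b^2\le C\alpha^2$, the mean is within $C\alpha$ of a projection of rank two. Apply Morrey's inequality to $\nabla v$, which vanishes at $x$.
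\end{proof}

\begin{lemma}\label{lengthlem}
There is $\eps_0>0$ such that the following hold for every smooth knot $K$, all $x\in K$, and all $r\le1/10$.
\begin{enumerate}[(a)]
\item\label{crude} $m(x,r)^2\le C(1+\lambda_{1/2}+\lambda_{1/2}\lambda_{3/2})(x,4r)$.
\item\label{fine} If $\lambda:=\lambda_{1/2}(x,5r)\le\eps_0$, then $m(x,r)\le2+C\lambda$. Moreover, some $y\in K\cap B(x,r)$ satisfies $|\Pi_{x,r}(z-y)|\le\frac1{10}|z-y|$ for all $z\in K\cap B(y,4r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale so that $r=1$.

\ref{crude} By (\ref{pde}) and (\ref{expand}), as distributions,
\[
\Delta u^{1/2}=\tfrac14u^{-3/2}(1+2P),\qquad\Delta\log u=\tfrac12Pu^{-2}+2\pi\Hh|_K .
\]
Test the first identity with a cutoff function and use $1+2P\ge\frac12-2P^2$. This gives $I:=\int_{B(x,2)}u^{-3/2}\le C(1+\lambda_{3/2})$. Testing the second and applying Cauchy--Schwarz,
\[
m\le C\int_{B(x,2)}\big(|\log u|+|P|u^{-2}\big)\le CI^{1/2}\big(1+\lambda_{1/2}^{1/2}\big).
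\]

\ref{fine} Let $\hat\mu$ be the restriction of $t^{1/2}\mu$ to $B(x,5)$. Its mass is at most $3\lambda$. Fix a small absolute $\delta>0$, and take $\eps_0$ much smaller. Call $y\in K\cap B(x,1)$ \emph{good} if $\hat\mu(B(y,\rho))\le\delta\rho$ for all $\rho$.

For each other $y$, choose a radius $\rho_y$ that violates this inequality and exceeds half the supremum of such radii. Then $\rho_y\le3\lambda/\delta$ and $\lambda_{1/2}(y,20\rho_y)\le1$. So $m(y,5\rho_y)\le C$ by \ref{crude}. By the Vitali covering lemma, the points that are not good have total length at most $C\lambda/\delta$. In particular, good points exist.

If $y$ is good, then $\alpha(y,\rho)^2\le\delta\rho^{1/2}$ for $\rho\le4$. Hence
\[
\Gamma(y):=\sum_{i\ge-2}\alpha(y,2^{-i})\le C\delta^{1/2}.
\]
By Lemma \ref{flatlem} and telescoping, $|\Pi_{y,2^{-i}}-\Pi_{x,1}|\le C\Gamma(y)$ for all $i\ge-2$. Since $\nabla v=0$ on $K$, the same lemma gives
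\[
|\Pi_{x,1}(z-y)|\le C\Gamma(y)|z-y|\qquad\text{for }z\in K\cap B(y,4).
\]
This proves the last claim. It also shows that the good set projects injectively to the line $\ker\Pi_{x,1}$, with Jacobian at least $1-C\Gamma^2\ge\frac12$. So its length is at most $2+C\int_{\rm good}\Gamma^2$, and its length in any ball of radius $\rho$ is at most $4\rho$. By Cauchy--Schwarz and Fubini,
\[
\int_{\rm good}\Gamma^2\le C\sum_i2^{i/2}\int_{\rm good}\alpha(y,2^{-i})^2ds_y\le C\sum_i2^{i/2}\int_{B(x,5)\cap\{t\le2^{-i}\}}t\,d\mu\le C\lambda.\qedhere
\]
\end{proof}

\section{Renormalized volume and level sets}\label{volsec}
Let $\Sigma_c=\{u=c\}$. Where $q>0$, let $H=\diver\nu$ and $G$ be the mean and Gauss curvatures of the level sets, and define
\[
W=\frac{\nabla q}u+\frac{\nabla u}{u^2},\qquad S=\frac1q\left|u\nabla q-\tfrac12P\nu\right|^2+\tfrac12(q-1)^2(q+1).
\]
For a regular value $c$, put
\[
\Phi(c)=\vol_{g^+}(\{u>c\})-\int_{\Sigma_c}W\cdot\nu .
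\]

\begin{lemma}
Where $q>0$, we have
\begin{gather}
u^{-3}+\diver W=Su^{-3}-2Gq/u,\label{ident}\\
S\ge q(q-uH)^2+\tfrac12(q-1)^2(q+1).\label{slower}
\end{gather}
\end{lemma}
\begin{proof}
The second fundamental form of a level set is $q^{-1}\nabla^2u|_{\nu^\perp}$. Together with Bochner's formula, this gives
\begin{align*}
2Gq^2&=(\Delta u)^2-|\nabla^2u|^2-2\Delta u\,\partial_\nu q+2|\nabla q|^2,\\
q\Delta q&=|\nabla^2u|^2+\nabla u\cdot\nabla\Delta u-|\nabla q|^2 .
\end{align*}
Add these and insert (\ref{pde}). Writing $\xi=u\partial_\nu q$, we find
\[
u^2(\Delta q+2Gq)=q^{-1}\left(|u\nabla q|^2+\xi+\tfrac14(3q^2-1)P\right).
\]
Also $1+u^3\diver W=u^2\Delta q-q\xi-\frac12P$. Therefore
\[
1+u^3\diver W+2Gqu^2=q^{-1}\left(|u\nabla q|^2-P\xi+\tfrac14(3q^2-1)P\right)-\tfrac12P=S .
\]
Finally, $\Delta u=\partial_\nu q+qH$ gives $\xi-\frac12P=q(q-uH)$, which implies (\ref{slower}).
\end{proof}

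\begin{proposition}\label{volprop}
There is $\eps_1>0$ with the following properties. Let $K$ be admissible with $|\mu|<\infty$, and let $c\le1/10$.
\begin{enumerate}[(a)]
\item\label{exact} The limit $\Phi(0+)$ exists. If $b\le\eps_1$ on $\{u\le c\}$, it equals $\Phi(c)+\int_{u<c}S\,dV$.
\item\label{limit} If $K$ is smooth, then $\Phi(0+)=V(K)$.
\item\label{upper} If $K$ is smooth, then $V(K)\le C(1+|\mu|)$.
\item\label{mono} Let $K$ be smooth and let $c$ be a regular value. Suppose that $u>c$ on some loop through $\infty$ that has nonzero linking number with $K$. Then
\[
V(K)\ge\Phi(c)+C^{-1}\int_{u<c}P^2dV .
\]
\end{enumerate}
\end{proposition}
We accordingly define $V(K)=\Phi(0+)$ for every admissible $K$ with $|\mu|<\infty$.

\begin{proof}
\ref{exact} Where $b\le\eps_1$, we have $q\approx1$ and $S\le Cb^2$. By Lemma \ref{pointlem}, the principal curvatures of the level sets, multiplied by $u$, are close to $0$ and $1$ there. So these level sets carry line fields and have Euler characteristic zero. Integrate (\ref{ident}) between two levels, using the coarea formula and Gauss--Bonnet. By Lemma \ref{interplem}, the hypothesis holds for all small $c$.

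\ref{limit} By (\ref{expand}), the right side of (\ref{ident}) is $O(t^{-2})$, and the region between $\{u=\eps\}$ and $\{t=\eps\}$ has Euclidean volume $O(\eps^3)$. We may therefore compute $\Phi(0+)$ using the surfaces $\{t=\eps\}$. On them, $W\cdot\partial_t=t^{-2}-t^{-1}\langle\kappa,\omega\rangle+O(t^{\delta-1})$. The flux is $2\pi|K|/\eps+o(1)$, and we compare with (\ref{vdef}).

\ref{upper} Let $\zeta$ be a smooth function of $(\nabla u,u\nabla^2u)$ that equals $1$ wherever $b\le\eps_1$, and is supported where $q\ge\frac12$ and the principal curvatures differ by at least $1/(2u)$. On its support, let $\pm e$ be the unit direction of the smaller principal curvature. The tangent field $Y=\nabla^\Sigma_ee-(\diver_\Sigma e)e$ does not depend on the sign, and $\diver_\Sigma Y=G$. Hence $\diver(qY/u)=Gq/u$. Put
\[
\widetilde W=\zeta\,\frac{\nabla q+2qY}u+\frac{\nabla u}{u^2}.
\]
Then $u^{-3}+\diver\widetilde W$ equals $Su^{-3}$ where $b<\eps_1$, and it is $O(t^{-3})$ on $\{t<1\}$. So it is at most $Cb^2t^{-3}$. The fields $\widetilde W$ and $W$ have the same flux through low level sets. By the coarea formula and Lemma \ref{boundlem},
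\begin{equation}\label{goodlevel}
\text{some regular value $c\in[\tfrac1{20},\tfrac1{10}]$ has }\operatorname{Area}(\Sigma_c)\le C.
\end{equation}
Also $\vol_{g^+}(\{u>c\})\le C$ for this $c$. Apply the divergence theorem below this level.

\ref{mono} Let $c'<c$ be a regular value, and let $\Omega=\{c'<u<c\}$. In $W$, multiply $\nabla q/u$ by $\chi(q/\eps)$, where $\chi$ is nondecreasing, vanishes near $0$, and equals $1$ on $[1,\infty)$. In the divergence, the term containing $\chi'$ is nonnegative. So is $u^{-3}+\diver(u^{-2}\nabla u)=-\frac12Pu^{-3}$, where $q\le1$. For small $\eps$, therefore,
\[
\Phi(c')-\Phi(c)\ge\int_\Omega\chi(q/\eps)\left(Su^{-3}-2Gq/u\right)dx .
\]
By (\ref{slower}) and $G\le H^2/4$, the expression in parentheses is at least $-q^3u^{-3}$. So Fatou's lemma applies as $\eps\to0$. The critical set of the analytic function $u$ is null. By (\ref{slower}), Sard's theorem, and the coarea formula,
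\[
\Phi(c')-\Phi(c)\ge C^{-1}\int_\Omega P^2dV+\int_{c'}^c\left(\int_{\Sigma_s}(q/u-H)^2-2G\right)\frac{ds}s .
\]
We claim that each component of a regular level $\Sigma_s$ contributes nonnegatively. This is clear from Gauss--Bonnet unless the component is a sphere. A sphere bounds a ball in $\R^3$, and this ball misses the given loop. It cannot contain $K$, since the linking number is nonzero. Thus $U$ is subharmonic in the ball, and $\nu$ points inward. Where the sphere touches the boundary of its convex hull, we then have $H\le0$ and $(q/u-H)^2\ge4G$. The integral of $G$ over this set is at least $4\pi$. So the contribution is at least $16\pi-8\pi>0$. Now let $c'\to0$.
\end{proof}

\section{Comparison with the M\"obius energy}\label{compsec}
In this section $K$ is a smooth knot, with arclength parametrization $\gamma$. Choose a Whitney family of balls $B_i=B_{x_i}$ such that the $\frac12B_i$ cover $\{0<t\le2\}$ and the $5B_i$ have bounded overlap. Write $t_i=t(x_i)$ and
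\[
\beta_i=t_i^{-1}\min_\ell\sup_{5B_i}|t-d_\ell| .
\]

\begin{proposition}\label{upperprop}
We have $|\mu|\le C(1+\sum\beta_i^2)$ and $1+\sum\beta_i^2\le CE(K)$.
\end{proposition}
\begin{proof}
If $\beta_i\le1/10$, let $u_i=d_\ell$ for a minimizing line. Otherwise let $u_i$ be the constant $t_i$. Glue the $u_i$ on $B_i$, together with $u$ on $\{t>2\}$, by a Whitney partition of unity. The result $u_0$ is comparable to $u$.

Suppose $t_i\le1$, and let $\beta_i^*$ be the largest $\beta_j$ among the balls meeting $4B_i$. If $\beta_i^*$ is small, we may apply (\ref{interior}) to neighboring $u_j$. This gives $|R[u_0]+2|\le C\beta_i^*$ on $B_i$, and we also have $|u_0/u_i-1|\le C\beta_i^*$ on $4B_i$. Both bounds are trivial if $\beta_i^*$ is not small. Applying (\ref{interior}) to $u$ and $u_i$, we obtain
\[
\mu(B_i)\le C(\beta_i^*)^2+C\int_{4B_i}(u/u_0-1)^2dV .
\]
The first claim follows by summing and using Lemma \ref{stablem} with $w=1$.

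For the second, write $E=\int E(s)\,ds$, where $E(s)$ is the inner integral. For $r\le1/2$, let
\[
e(s,r)=1-\frac{|\gamma(s+r)-\gamma(s-r)|}{2r}.
\]
Directly from the definition, $\iint e\,r^{-2}dr\,ds\le CE$. Call $(s,r)$ \emph{crowded} if some point of $K\cap B(\gamma(s),r/4)$ lies outside the arc $\gamma([s-r,s+r])$. The points within arclength $r/8$ of such a point contribute at least $C^{-1}/r$ to $E(s)$. So for fixed $s$, the integral of $r^{-2}$ over all crowded $r$ is at most $CE(s)$. If we redefine $e=1$ at crowded pairs, the bound $\iint e\,r^{-2}dr\,ds\le CE$ therefore persists.

Suppose $t_i\le10^{-3}$, and let $\gamma(s_i)$ be a point nearest to $x_i$. We claim that $\beta_i^2\le Ce(s,r)$ on the box $|s-s_i|\le t_i$, $100t_i\le r\le200t_i$. We may assume that $e$ is small, so that the pair is not crowded. Then on $5B_i$, the function $t$ is the distance to the arc. On $[s-r,s+r]$, the variance of $\gamma'$ is at most $2e$. So the arc stays within $Cr\sqrt e$ of the linear parametrization of its chord, which proves the claim. The boxes have bounded overlap, each has $r^{-2}dr\,ds$ measure $1/100$, and only boundedly many $t_i$ exceed $10^{-3}$. Since $E\ge4$, we are done.
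\end{proof}

\begin{proposition}\label{lowerprop}
We have $E(K)\le C(1+|\mu|)^{4/3}$.
\end{proposition}
\begin{proof}
Insert $d^{-2}=2\int_d^\infty r^{-3}dr$ in both terms of $E$. This gives
\[
E\le C|K|^2+2\int_0^{1/20}\int_K(m(x,r)-2)\,ds_x\,\frac{dr}{r^2}.
\]
Fix $r$, and take a maximal $r$-separated set $\{y_i\}\subset K$. Then
\[
\int_{K\cap B(y_i,r)}(m(x,r)-2)\,ds_x\le Cr\,(\lambda_{1/2}+\lambda_{1/2}\lambda_{3/2})(y_i,8r).
\]
This follows from Lemma \ref{lengthlem}\ref{fine} if $\lambda_{1/2}(y_i,8r)\le\eps_0/2$. Otherwise it follows from Lemma \ref{lengthlem}\ref{crude}, since the left side is at most $Cr\,m(y_i,2r)^2$.

On $\{t<1\}$, let $f_1=b^2t^{-5/2}$ and $f_2=b^2t^{-3/2}$. Summing over $i$, we get
\[
\frac1r\int_K(m-2)\,ds\le C\int_{t\le8r}(t/r)^{1/2}d\mu+\frac C{r^2}\iint_{|z-z'|\le16r}f_1(z)f_2(z')\,dz\,dz' .
\]
Integrate against $dr/r$, and bound $|K|^2$ by Lemma \ref{lengthlem}\ref{crude} at $r=1/10$. With the Hardy--Littlewood--Sobolev inequality, this yields
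\[
E\le C(1+|\mu|)+C\iint\frac{f_1(z)f_2(z')}{|z-z'|^2}\le C(1+|\mu|)+C\|f_1\|_{L^{6/5}}\|f_2\|_{L^2}.
\]
As $b$ is bounded, $\|f_1\|_{L^{6/5}}\le C|\mu|^{5/6}$ and $\|f_2\|_{L^2}\le C|\mu|^{1/2}$.
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem \ref{compthm} and Corollary \ref{crosscor}]
The upper bound follows from Propositions \ref{volprop}\ref{upper} and \ref{upperprop}.

Large dilations of $K$ about one of its points converge, as subsets of $\Sp^3$, to the tangent line, and they link a fixed round circle about that line. So after a M\"obius transformation we may assume that $K$ lies close to the unit circle and links its axis, with $t\ge1/2$ on the axis. There $u>1/10$, by Lemma \ref{boundlem}. For $c$ as in (\ref{goodlevel}), we have $\Phi(c)\ge-C$. Proposition \ref{volprop}\ref{mono}, together with (\ref{interp}) for a small absolute $\rho$, shows that in this position
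\begin{equation}\label{vmu}
V(K)\ge C^{-1}|\mu|-C.
\end{equation}
Now apply Proposition \ref{lowerprop}. The corollary follows from $E\ge2\pi\cross(K)$.
\end{proof}

\section{Existence of minimizers}\label{existsec}
Fix a prime knot type $\mathcal K$. Let $V_{\mathcal K}$ be the infimum of $V$ over its smooth representatives, which is finite by Theorem \ref{compthm}. This section proves the following.

\begin{proposition}\label{existprop}
There is an admissible $C^1$ knot $K$ of type $\mathcal K$ with $V(K)\le V_{\mathcal K}$. For some $a>0$, it satisfies $\int t^{-2a}d\mu<\infty$, and its arclength parametrization lies in the Sobolev space $H^{3/2+a}$.
\end{proposition}

\subsection{The limit curve}
A \emph{knotted ball} for a smooth knot is a tame three-ball in $\Sp^3$ that meets it in a single knotted arc, transverse to the boundary. For a prime knot, any two knotted balls intersect.

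Take a minimizing sequence $K_j$, and send a point of each $K_j$ to $\infty$. The complement of a small round ball centered on $K_j$ is a knotted ball. So $\R^3$ contains knotted balls, and no knotted ball is very small. Rescale so that the infimum of their Euclidean diameters is $1$, and translate so that one of them lies in $B(0,2)$. Every knotted ball meets this one. Hence all knotted balls have spherical diameter bounded below, uniformly in $j$.

By Theorem \ref{compthm}, the energies $E(K_j)$ are bounded. We use two facts from \cite{fhw}. Sending a point of a knot to $\infty$ gives an open curve of energy $E-4$. Also, a bound on the energy of an open or closed curve bounds $d_K(x,y)/|x-y|$. Thus the $K_j$ have bounded length in $B(0,1)$, and a subsequence misses a fixed ball.

Invert in that ball. After passing to a further subsequence, the constant speed parametrizations converge uniformly to a bi-Lipschitz parametrization of a Jordan curve $K$. We scale so that $\diam K=2$. There is $\delta_0>0$ such that
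\begin{equation}\label{noknot}
\text{no $K_j$ has a knotted ball of diameter less than $\delta_0$.}
\end{equation}
By Lemma \ref{boundlem}, and Harnack's inequality near $\infty$, we may assume that the metrics $g_j^+$ converge smoothly on compact subsets of $\Sp^3\setminus K$. So $K$ is admissible, and $\nabla v_j\to\nabla v$ locally uniformly on $\R^3$. Proposition \ref{upperprop} gives $|\mu_j|\le C$, and then $|\mu|<\infty$ by Fatou's lemma.

Fix a loop through $\infty$ that links $K$, and hence links $K_j$ for large $j$. For small $c$, Proposition \ref{volprop}\ref{mono} gives $V(K_j)\ge\Phi_j(c)$, and $\Phi_j(c)\to\Phi(c)$. Therefore
\begin{equation}\label{lsc}
V(K)\le V_{\mathcal K}.
\end{equation}

\subsection{Smoothings and the knot type}
Let $\rho>0$ be small. For $x\in K$, write $\alpha_x=\alpha(x,20\rho)$ and $\Pi_x=\Pi_{x,20\rho}$, and let $\ell_x=x+\ker\Pi_x$. Since $|\mu|<\infty$, we have $\alpha_x\to0$ uniformly as $\rho\to0$.

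Let $v^\rho$ be the convolution of $v$ with a radial mollifier of radius $\rho$. By Lemma \ref{flatlem}, on $B(x,10\rho)$ the $k$th derivative of $\nabla v^\rho(z)-\Pi_x(z-x)$ is $O(\alpha_x\rho^{1-k})$ for each $k\ge0$. Let $\Pi^\rho$ be the spectral projection of $\nabla^2v^\rho$ for its two largest eigenvalues, and define
\[
K^\rho=\{z:\ t(z)<\rho,\ \Pi^\rho(z)\nabla v^\rho(z)=0\}.
\]
By the implicit function theorem, the solutions of $\Pi^\rho\nabla v^\rho=0$ in $B(x,9\rho)$ form a graph over $\ell_x$, with $k$th derivative $O(\alpha_x\rho^{1-k})$. On this graph $uq=|\nabla v|=O(\alpha_x\rho)$ and $q\approx1$ off $K$, so $t=O(\alpha_x\rho)$. Thus $K^\rho$ is a smooth closed curve, connected because $K$ is. Its closed $\rho$-neighborhood $N$ is a solid torus, which contains $K_j$ for large $j$.

We claim that $K^\rho$ has type $\mathcal K$. For $x\in K_j$ and $0<\tau<1$,
\[
\lambda_{1/2}^{(j)}(x,5\rho)\le\tau^{1/2}|\mu_j|+3\mu_j(\tau\rho\le t_j\le5\rho).
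\]
So these numbers are uniformly small if $\rho$ is small and then $j$ is large. Moreover, $\Pi^{(j)}_{x,\rho}$ is close to $\Pi_{x'}$ for nearby $x'\in K$, because $\nabla v_j\to\nabla v$. By Lemma \ref{lengthlem}\ref{fine}, every ball $B(x,\rho)$ centered on $K_j$ therefore contains a point $y\in K_j$ such that the normal disk of $N$ through $y$ meets $K_j$ only at $y$, and transversally.

Finitely many of these disks cut $N$ into balls of diameter at most $C\rho$, each meeting $K_j$ in a single arc. For small $\rho$, all these arcs are unknotted by (\ref{noknot}). Hence $K_j$ is isotopic to the core of $N$. This proves the claim. With (\ref{lsc}), it gives
\begin{equation}\label{compete}
V(K)\le V(K^\rho).
\end{equation}

\subsection{Decay}
In this subsection, primes denote quantities belonging to $K^\rho$. Let $\chi$ be a cutoff equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$, and put
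\[
u_0=\chi(t'/\rho)\,t'+(1-\chi(t'/\rho))\,u,\qquad n_\rho=\int_{t<20\rho}(t/\rho)\,d\mu .
\]
Consider the set $B(x,3\rho)\cap\{t'\ge\rho/8\}$. There $|P|\le C\alpha_x$ by Lemma \ref{interplem}, and so $u=|\nabla v|/q=d_{\ell_x}+O(\alpha_x\rho)$. By (\ref{interior}), this may be differentiated. The same estimates hold for $t'$. Closer to $K^\rho$, we have $R[t']+2=4(t'\Delta t'-1)$, and the curvature of $K^\rho$ is $O(\alpha_x/\rho)$. Consequently, on $B(x,2\rho)$,
\[
|R[u_0]+2|_k+\big||\nabla u_0|^2-1\big|_k\le C_k\alpha_x\,t'/\rho ,
\]
where the norms are now formed with $t'$. Also $R[u_0]=-2$ where $t'\ge\rho/2$.

The sum of $\alpha_x^2$ over a maximal $\rho$-separated subset of $K$ is at most $Cn_\rho$. Apply Lemma \ref{stablem} to $K^\rho$, with $w=\max(1,\min(t',1)/\rho)^\sigma$ for a small fixed $\sigma>0$. By interior Schauder estimates, $\eta=u'/u_0-1$ satisfies
\begin{equation}\label{etaest}
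\sup_{t'<1}w^2|\eta|_4^2+\int_{t'<1}w^2|\eta|_4^2\,dV'\le Cn_\rho .
\end{equation}
Since $n_\rho\to0$, Proposition \ref{volprop}\ref{exact} applies to both $K$ and $K^\rho$ with one fixed small $c$. We compare the two formulas in three regions.

Near the level $c$, we have $|\eta|_4\le C\rho^\sigma$. So $\Phi'(c)-\Phi(c)$, and the discrepancy there between the domains of integration, contribute $O(\rho^\sigma)$.

On $\{t'<\rho\}$, we have $\int S'dV'\le Cn_\rho$, whereas $\int S\,dV\ge C^{-1}\int_{t<\rho/2}P^2dV$.

In the remaining region $u_0=u$, and so
\[
|S'u'^{-3}-Su^{-3}|\le C\big(|\eta|_2^2+b|\eta|_2\big)t^{-3}\le C\big(w^2|\eta|_2^2+w^{-2}b^2\big)t^{-3}.
\]

Combining these estimates with (\ref{compete}) and (\ref{etaest}) bounds $\int_{t<\rho/2}P^2dV$. Then (\ref{interp}) gives
\[
\mu(t<\rho)\le C\rho^\sigma+C\int\min(t/\rho,\rho/t)^\sigma d\mu .
\]
After enlarging $C$, this holds for all $\rho\le1$. Multiply by $\rho^{-1-2a}$, where $0<a\le\sigma/4$, and integrate over $\eps<\rho<1$. We obtain
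\[
\frac1{2a}\int\left(\max(t,\eps)^{-2a}-1\right)d\mu\le C+C\int\max(t,\eps)^{-2a}d\mu ,
\]
with $C$ independent of $a$ and $\eps$. For small $a$ the last term is absorbed. Letting $\eps\to0$ gives $\int t^{-2a}d\mu<\infty$.

It follows that $b\le Ct^a$ and $\alpha(x,r)\le Cr^a$. By Lemmas \ref{pointlem} and \ref{flatlem} and Campanato's criterion, $A$ is H\"older continuous across $K$, and it is a projection of rank two on $K$. Near $x\in K$, the Jordan curve $K$ lies in the $C^1$ curve $\{z:A(x)\nabla v(z)=0\}$, and so coincides with it. Thus $K$ is $C^1$, and its unit tangent $\tau$ satisfies
\begin{equation}\label{trace}
A|_K=I-\tau\otimes\tau .
\end{equation}
Also $K^\rho\to K$ in $C^1$, so $K$ has type $\mathcal K$.

To finish, we use a trace inequality. Let $0\le\theta<1/2$, and let $F$ be continuous on $\{t<c\}$ and $C^1$ off $K$. Then the Sobolev seminorm of $F|_K$ satisfies
\begin{equation}\label{traceineq}
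[F|_K]_{H^{1/2+\theta}}^2\le C\int_{t<c}|\nabla F|^2t^{-1-2\theta}dx .
\end{equation}
Indeed, put $f(x,r)^2=r^{-1}\int_{B(x,r)}|\nabla F|^2$. If $x,y\in K$ are a small arclength $r$ apart, then Poincar\'e's inequality and telescoping give
\[
|F(x)-F(y)|\le C\sum_{i\ge-1}\big(f(x,2^{-i}r)+f(y,2^{-i}r)\big).
\]
By Minkowski's inequality, the left side of (\ref{traceineq}) is at most a constant times $\int_0^c\int_Kf^2r^{-2-2\theta}ds\,dr$. Fubini's theorem bounds this by the right side.

Take $F=A$ and $\theta=a$. By (\ref{trace}) and the continuity of $\tau$, we get $\tau\in H^{1/2+a}$. This completes the proof of Proposition \ref{existprop}.\qed

\section{Smoothness of minimizers}\label{smoothsec}
Let $K$ and $a$ be as in Proposition \ref{existprop}. We are free to decrease $a$. Let $\gamma$ be the arclength parametrization of $K$, and let $\|\cdot\|_s$ be the norm of $H^s$ on its parameter circle. Fix $c_0>0$ so that $b$ is small on $\{t<2c_0\}$.

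The manifold $(\Sp^3\setminus K,g^+)$ has bounded geometry. Let $\langle F\rangle(x)$ be the $C^{k,1/2}$ norm of $F$ on the unit $g^+$-ball about $x$. Let $\X^\theta$ and $\Y^\theta$ consist of those $F$ for which $\min(t,1)^{-\theta}\langle F\rangle$ lies in $L^2(dV)$ and in $L^\infty$, respectively. We suppress $k$, which is large and drops by one with each differentiation. We have
\begin{equation}\label{products}
\X^\theta\subset\Y^\theta,\qquad\Y^\theta\cdot\Y^{\theta'}\subset\Y^{\theta+\theta'},\qquad\X^\theta\cdot\Y^{\theta'}\subset\X^{\theta+\theta'}.
\end{equation}
The weighted estimate in the proof of Lemma \ref{stablem}, with Schauder estimates, shows that $\Delta_{g^+}-1$ is invertible on $\X^\theta$ for $|\theta|\le a$, provided $a$ is small.

\subsection{Nearby curves}
For small $\phi\in H^{3/2+a}$, let $K_\phi$ be the $C^1$ knot parametrized by $\gamma+\phi$.

\begin{lemma}\label{smoothlem}
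For small $\phi$, the curve $K_\phi$ is admissible with $|\mu|<\infty$. The function $J(\phi)=V(K_\phi)$ is smooth, and $dJ$ is a smooth map into $(H^{3/2-a})^*=H^{-3/2+a}$.
\end{lemma}
\begin{proof}
\emph{Extension.} For each small Whitney ball $B_i$, let $I_i$ be the parameter interval of length $t_i$ centered at a point nearest to $x_i$. With bars denoting means over $I_i$, consider the affine map
\[
z\mapsto\bar\phi+\overline{\phi'}\;\frac{\overline{\gamma'}\cdot(z-\bar\gamma)}{|\overline{\gamma'}|^2}.
\]
Glue these maps by a Whitney partition of unity, and cut off so that the result $X_\phi$ is supported in $\{t<c_0\}$. It is linear in $\phi$.

Let $o_i$ denote mean oscillation on a fixed large multiple of $I_i$, and put $\eps_i=o_i(\phi')+|\overline{\phi'}|\,o_i(\gamma')$. On that interval, the affine map composed with $\gamma$ differs from $\phi$ by $O(t_i\eps_i)$. The maps belonging to neighboring balls differ by $O(t_i\eps_i)$ on $B_i$. For $|\theta|\le a$, the definition of the Sobolev seminorm gives $\sum t_i^{-2\theta}o_i(f)^2\le C\|f\|_{1/2+\theta}^2$. If also $\theta\ne0$, Sobolev embedding gives $|\overline{\phi'}|\le Ct_i^{\min(\theta,0)}\|\phi\|_{3/2+\theta}$. Hence
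\begin{equation}\label{extend}
\|u\nabla^2X_\phi\|_{\X^\theta}\le C\|\phi\|_{3/2+\theta},\qquad\|\nabla X_\phi\|_{\Y^{\min(\theta,0)}}\le C_\theta\|\phi\|_{3/2+\theta}.
\end{equation}
The first estimate holds for all $|\theta|\le a$, and the second for $0<|\theta|\le a$. For small $\phi\in H^{3/2+a}$, the map $\Theta=\mathrm{id}+X_\phi$ is thus bi-Lipschitz, takes $\gamma$ to $\gamma+\phi$, and is a diffeomorphism off $K$. Write $M=d\Theta$.

\emph{The solution.} On $\{t<c_0\}$, let $\pm T$ be the unit eigenvector of $A$ with smallest eigenvalue. We look for the singular Yamabe function of $K_\phi$ in the form
\[
u_\phi\circ\Theta=u\,\frac{|MT\times M\nabla u|}{|MT|\,|T\times\nabla u|}\,(1+\eta),\qquad\eta\in\X^a .
\]
The fraction is $1$ where $M=I$, and we extend it by $1$. It is chosen so that, if $u=d_\ell$, $\Theta$ is affine, and $\eta=0$, then $u_\phi=d_{\Theta\ell}$.

The jets of the functions $d_\ell$ form a compact manifold. On $\{t<c_0\}$, write the jet of $u$ as $j_0+j_1$, where $j_0$ is the nearest point of this manifold. Then $j_0\in\Y^0$, and $j_1\in\X^a$ by Lemma \ref{interplem}. Put
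\[
Y=(j_0,M)\in\Y^0,\qquad Z=\big(j_1,\ (u^i\nabla^iM)_{i\ge1},\ (u^i\nabla^i\eta)_{i\ge0}\big)\in\X^a,
\]
with finitely many $i$ as needed. Any smooth function of the jet of $u_\phi$, composed with $\Theta$, has the form $\Psi(Y,Z)$ with $\Psi$ smooth. Suppose that the function vanishes on the jets of the $d_\ell$, as $R+2$, $q-1$, and $u\nabla q$ do. Then $\Psi(Y,0)=0$. So $\Psi$ and its $Y$-derivatives depend smoothly on $(\phi,\eta)$ with values in $\X^a$, while its other derivatives do so with values in $\Y^0$.

In particular, $(\phi,\eta)\mapsto(R[u_\phi]+2)\circ\Theta$ is smooth into $\X^a$. It vanishes at the origin, where its $\eta$-derivative is $4(\Delta_{g^+}-1)$. The implicit function theorem gives a smooth solution $\eta(\phi)$. So $K_\phi$ is admissible, and $\int t^{-2a}d\mu$ is finite for $K_\phi$ as well.

\emph{The functional.} Let $p=(q_\phi-1,u_\phi\nabla q_\phi)\circ\Theta\in\X^a$. Apply Proposition \ref{volprop}\ref{exact} to $K_\phi$, average over $c$ against a bump function, and change variables by $\Theta$. The result is
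\begin{equation}\label{jform}
J=J_0+\int\mathcal Q(p,p)\,dV .
\end{equation}
Here $J_0$ is the integral, over a compact subset of $\Sp^3\setminus K$, of a smooth function of $X_\phi$, $\eta$, and finitely many of their derivatives. The quadratic form $\mathcal Q$ depends smoothly on $\phi$ in $\Y^0$. By the definition of $S$, it is uniformly positive definite near $K$. Thus $J$ is smooth.

Now let a dot denote differentiation in a direction $\psi$. By (\ref{extend}), the norm $\|\psi\|_{3/2-a}$ controls $\dot M$ in $\Y^{-a}$ and $u\nabla\dot M$ in $\X^{-a}$. The linearized equation is $\Psi_Y\dot Y+\Psi_Z\dot Z=0$, with $\Psi_Y\in\X^a$. The operator acting on $\dot\eta$ in it is invertible on $\X^{-a}$ and depends smoothly on $\phi$. Hence the maps sending $\psi$ to $\dot\eta\in\X^{-a}$, $\dot p\in\X^{-a}$, and $\dot{\mathcal Q}\in\Y^{-a}$ are bounded on $H^{3/2-a}$, and they depend smoothly on $\phi$. Since $p\in\X^a$, the last claim follows by differentiating (\ref{jform}).
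\end{proof}

\subsection{The second variation}
\begin{lemma}\label{gardlem}
The Hessian $\mathcal B$ of $J$ at $0$ satisfies
\[
\|\psi\|_{3/2}^2\le C\left(|\mathcal B(\psi,\psi)|+\|\gamma'\cdot\psi'\|_{1/2}^2+\|\psi\|_0^2\right).
\]
\end{lemma}
\begin{proof}
Let $n=\|\psi\|_{3/2-a/2}$, and let dots denote derivatives at $0$ in the direction $\psi$. Differentiate the equation once and twice, and use (\ref{products}) and (\ref{extend}) as above. We find that $\dot Z,\dot p\in\X^{-a/2}$ and $\dot Y,\dot{\mathcal Q}\in\Y^{-a/2}$ have norms at most $Cn$, and that $\ddot\eta,\ddot p\in\X^{-a}$ and $\ddot{\mathcal Q}\in\Y^{-a}$ have norms at most $Cn^2$. In the second derivative of (\ref{jform}), the term $\ddot J_0$ and every term containing an undifferentiated $p\in\X^a$ are therefore $O(n^2)$. Only $2\int\mathcal Q(\dot p,\dot p)\,dV$ remains. Writing $\dot P$ and $\dot A$ for the derivatives of $P_\phi\circ\Theta$ and $A_\phi\circ\Theta$, we conclude that
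\begin{equation}\label{g1}
\int_{t<2c_0}\dot P^2dV\le C|\mathcal B(\psi,\psi)|+Cn^2 .
\end{equation}
The case $\theta=0$ of the first estimate in (\ref{extend}) gives, in the same way,
\begin{equation}\label{g2}
\int_{t<2c_0}|\dot P|_4^2\,dV\le C\|\psi\|_{3/2}^2 .
\end{equation}

Next, compose the identity $u_\phi\nabla A_\phi\in\mathcal I_3$ of Lemma \ref{pointlem} with $\Theta$, and differentiate it. Where the derivative falls on a coefficient, or on a factor arising from the change of variables, the resulting term is a product of an element of $\Y^{-a/2}$ of norm $O(n)$ with a fixed element of $\X^a$. So by (\ref{traceineq}),
\begin{equation}\label{g3}
[\dot A|_K]_{H^{1/2}}^2\le C\int_{t<c_0}|u\nabla\dot A|^2dV\le C\int_{t<c_0}|\dot P|_3^2\,dV+Cn^2 .
\end{equation}
Here $\dot A$ is continuous up to $K$, because $A_\phi\circ\Theta$ is, and it depends differentiably on $\phi$ in the supremum norm. Formula (\ref{trace}) holds for each $K_\phi$, by the same proof. Differentiating it gives
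\[
\psi'=-(\dot A|_K)\gamma'+(\gamma'\cdot\psi')\gamma',\qquad\big|\dot A|_K\big|\le C|\psi'| .
\]
Multiplication by $\gamma'\in H^{1/2+a}$ is bounded on $H^{1/2}$. Combine this with (\ref{g3}), and interpolate $|\dot P|_3$ between (\ref{g1}) and (\ref{g2}). Finally, interpolate $n$ between $\|\psi\|_0$ and $\|\psi\|_{3/2}$. Absorbing the small multiples of $\|\psi\|_{3/2}^2$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minthm}]
Whenever $\phi$ is small and $\gamma+\phi$ is smooth, we have $J(\phi)\ge V_{\mathcal K}\ge J(0)$. Such $\phi$ are dense. So $J(0)=V_{\mathcal K}$, and $J$ is minimized at $0$. It remains to prove that $\gamma$ is smooth.

Let $\pi_N$ be the projection onto Fourier modes of order at most $N$, and define
\[
\mathcal F(\phi)=\big(dJ(\phi),\ |\gamma'+\phi'|^2,\ \pi_N\phi\big).
\]
By Lemma \ref{smoothlem}, this is a smooth map into $H^{-3/2+a}\oplus H^{1/2+a}\oplus\operatorname{im}\pi_N$. By the symmetry of $\mathcal B$ and interpolation, its derivative at $0$ is bounded as an operator
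\[
d\mathcal F_0:H^{3/2+\theta}\to H^{-3/2+\theta}\oplus H^{1/2+\theta}\oplus\operatorname{im}\pi_N
\]
for all $|\theta|\le a$. If $N$ is large, Lemma \ref{gardlem} shows that it is bounded below for $\theta=0$. \v{S}ne\u{\i}berg's theorem \cite{sn} (see also \cite[Appendix A]{abes}) states that, for a bounded operator between complex interpolation scales, the set of interior parameters at which it is bounded below is open. So after decreasing $a$, we may assume that $d\mathcal F_0$ is bounded below for $\theta=a$. The spaces are Hilbert spaces, so by the inverse function theorem $\mathcal F$ has a smooth local left inverse $\mathcal G$.

Let $\phi_s=\gamma(\cdot+s)-\gamma$. This depends continuously on $s$ in $H^{3/2+a}$, and $K_{\phi_s}=K$. So $\phi_s$ also minimizes $J$ for small $s$. Therefore
\[
\phi_s=\mathcal G(0,1,\pi_N\phi_s).
\]
The right side is smooth in $s$, since $\pi_N\phi_s$ is a trigonometric polynomial in $s$. Evaluating at a fixed parameter value shows that $\gamma$ is smooth.
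\end{proof}

\section{The Hopf link}\label{hopfsec}
In this section the background is the round sphere. The function $U=u^{-1/2}$ now satisfies $\Delta U=\frac34U+\frac14U^5$. This is the Euler--Lagrange equation of the convex density
\[
e[\psi]=|\nabla\psi|^2+\tfrac34\psi^2+\tfrac1{12}\psi^6 .
\]
We write $\fp\int$ for the constant term, as $\eps\to0$, of an integral over $\{t>\eps\}$.

For $L_0$, uniqueness and symmetry give $U=\varphi(t)$ on $0<t\le\pi/4$, where
\[
\varphi''+2\cot(2t)\varphi'=\tfrac34\varphi+\tfrac14\varphi^5,\qquad\varphi'(\pi/4)=0 .
\]
By (\ref{expand}), $\varphi=t^{-1/2}(1+O(t^{1+\delta}))$. Since $(\sin(2t)\varphi')'>0$, we have $\varphi'<0$ on $(0,\pi/4)$, and hence $\varphi''>0$. So the function $e(t)=\varphi'^2+\frac34\varphi^2+\frac1{12}\varphi^6$ has $e'<0$. Extend $\varphi$ by a constant for $t\ge\pi/4$, and set
\[
e_*=e(\pi/4),\qquad k_0=\fp\int_0^{\pi/4}(e-e_*)\,\pi\sin2t\,dt .
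\]

\begin{lemma}\label{tubelem}
For a smooth link $L$, let $D(r)=\pi|L|\sin^2r-\vol_g(\{t<r\})$. Then
\[
V(L)\ge-12\pi^2e_*-6k_0|L|+6\int_0^{\pi/4}|e'(r)|D(r)\,dr .
\]
For $L_0$, equality holds and $D=0$ on $(0,\pi/4)$. Moreover, $k_0<0$.
\end{lemma}
\begin{proof}
We have $e[U]=\diver(U\nabla U)-\frac16U^6$. By (\ref{expand}), the boundary term on $\{t=\eps\}$ is $\pi|L|/\eps+o(1)$. So $\fp\int e[U]=-V(L)/6$. Let $\psi=\varphi(t)$. By convexity,
\[
e[\psi]-e[U]\ge2\diver\big((\psi-U)\nabla U\big).
\]
On $\{t=\eps\}$, the flux density of $(\psi-U)\nabla U$ with respect to $ds\,d\omega$ is a multiple of $\langle\kappa,\omega\rangle$ plus $O(\eps^\delta)$. Its integral tends to zero. Hence $-V(L)/6\le\fp\int e(t)$, with equality for $L_0$.

Fermi coordinates show that $D(r)=0$ while the tube of radius $r$ is embedded. The layer cake formula therefore gives
\[
\fp\int e(t)=2\pi^2e_*+k_0|L|-\int_0^{\pi/4}|e'|D\,dr .
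\]
This proves the first two claims.

For a single great circle, $U=(\sin t)^{-1/2}$. So $\varphi\ge(\sin t)^{-1/2}$ by the maximum principle. It follows that $e_*\ge\frac{11}{12}\sqrt2$ and
\[
V(L_0)\ge4\pi\fp\int_0^{\pi/4}\frac{\pi\sin2t}{\sin^3t}\,dt=-8\sqrt2\,\pi^2 .
\]
Thus $-24\pi k_0=V(L_0)+12\pi^2e_*\ge3\sqrt2\,\pi^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hopfthm}]
The convex hulls in $\R^4$ of the two components $K_1,K_2$ must meet, since otherwise a hyperplane would separate them. A common point lies in the open unit ball. The M\"obius group acts on this ball projectively and transitively, so we may assume that the point is the origin. Then neither component lies in an open hemisphere. By Fenchel's lemma on closed spherical curves, $|K_i|\ge2\pi$, and for a smooth curve equality forces a great circle.

Let $r\le\pi/4$. No ball of radius $r$ contains $K_i$. So if $x$ is at distance less than $r$ from $K_i$, then $\partial B(x,r)$ meets $K_i$ at least twice. Let a sphere of radius $r$ move with its center along $K_i$ at unit speed. Its normal velocity is $\cos\vartheta$, where $\vartheta$ is the angle from the direction of motion. The area formula gives
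\[
\int_{\Sp^3}\#\big(K_i\cap\partial B(x,r)\big)\,dV_g(x)=|K_i|\sin^2r\int_{\Sp^2}|\cos\vartheta|=2\pi|K_i|\sin^2r .
\]
Hence the $r$-neighborhood of $K_i$ has volume at most $\pi|K_i|\sin^2r$, and so $D\ge0$. By Lemma \ref{tubelem},
\[
V(L)-V(L_0)\ge6|k_0|\,(|L|-4\pi)+6\int_0^{\pi/4}|e'|D\,dr\ge0 .
\]
If equality holds, then both components are great circles and $D=0$. Their $r$-neighborhoods are then disjoint for all $r<\pi/4$. So the circles are at distance $\pi/2$, and they lie in orthogonal planes. The converse follows from conformal invariance.
\end{proof}

\section{Calculations}\label{calcsec}
We finish the proofs of Theorem \ref{compthm} and Corollary \ref{crosscor} with two families of examples.

\subsection{Tightly packed knots}
Suppose that $K$ has an embedded normal tube of radius $r_0$. The ratio $\mathcal L=|K|/r_0$ is its ropelength. We have $\beta_i\le C\min(1,t_i/r_0)$, and at most $C|K|/r$ Whitney balls have $r\le t_i\le2r$. So $\sum\beta_i^2\le C\mathcal L$. Propositions \ref{volprop}\ref{upper} and \ref{upperprop} give $V(K)\le C\mathcal L$.

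There are knots of arbitrarily large crossing number with $\mathcal L\le C\cross(K)^{3/4}$ \cite{bu,cks}. For these,
\[
V(K)\le C\cross(K)^{3/4}\le CE(K)^{3/4}.
\]
So the exponent $3/4$ is sharp in both statements.

\subsection{Corrugated circles}
Let $K_N$ be the plane curve given in polar coordinates by $r=1+N^{-1}\cos N\vartheta$. Its length and the ratio $d_K(x,y)/|x-y|$ are bounded uniformly in $N$, and its curvature is $O(N)$. The integrand of $E$ is therefore at most $C\min(N^2,d_K^{-2})$, and $E(K_N)\le CN$.

After dilation by $N$, the curve is everywhere close to a sine curve. So Lemma \ref{flatlem} forces $\alpha(x,10/N)\ge C^{-1}$ for all $x\in K_N$. Since $\alpha(x,r)^2\le\mu(B(x,r))$, we get $|\mu|\ge C^{-1}N$. The curve links the axis and stays at distance at least $1/2$ from it, so (\ref{vmu}) applies. Thus $V(K_N)\ge C^{-1}N-C$, and the exponent $1$ is sharp.

\begin{thebibliography}{ABES19}
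\bibitem[AMN16]{amn} I.~Agol, F.~C. Marques, and A.~Neves, \emph{Min-max theory and the energy of links}, J. Amer. Math. Soc. \textbf{29} (2016), 561--578.
\bibitem[Ang90]{an} S.~B. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 91--107.
\bibitem[ABES19]{abes} P.~Auscher, S.~Bortz, M.~Egert, and O.~Saari, \emph{Nonlocal self-improving properties: a functional analytic approach}, Tunis. J. Math. \textbf{1} (2019), 151--183.
\bibitem[AM88]{am} P.~Aviles and R.~C. McOwen, \emph{Complete conformal metrics with negative scalar curvature in compact Riemannian manifolds}, Duke Math. J. \textbf{56} (1988), 395--398.
\bibitem[Bis25]{bi} C.~J. Bishop, \emph{Weil--Petersson curves, $\beta$-numbers, and minimal surfaces}, Ann. of Math. (2) \textbf{202} (2025).
\bibitem[Bla12]{bl} S.~Blatt, \emph{Boundedness and regularizing effects of O'Hara's knot energies}, J. Knot Theory Ramifications \textbf{21} (2012), 1250010.
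\bibitem[Buc98]{bu} G.~Buck, \emph{Four-thirds power law for knots and links}, Nature \textbf{392} (1998), 238--239.
\bibitem[CKS98]{cks} J.~Cantarella, R.~B. Kusner, and J.~M. Sullivan, \emph{Tight knot values deviate from linear relations}, Nature \textbf{392} (1998), 237--238.
\bibitem[DEM21]{dem} G.~David, M.~Engelstein, and S.~Mayboroda, \emph{Square functions, nontangential limits, and harmonic measure in codimension larger than 1}, Duke Math. J. \textbf{170} (2021), 455--501.
\bibitem[FHW94]{fhw} M.~H. Freedman, Z.-X. He, and Z.~Wang, \emph{M\"obius energy of knots and unknots}, Ann. of Math. (2) \textbf{139} (1994), 1--50.
\bibitem[GW17]{gw} A.~R. Gover and A.~Waldron, \emph{Renormalized volume}, Comm. Math. Phys. \textbf{354} (2017), 1205--1244.
\bibitem[Gra17]{gr} C.~R. Graham, \emph{Volume renormalization for singular Yamabe metrics}, Proc. Amer. Math. Soc. \textbf{145} (2017), 1781--1792.
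\bibitem[He00]{he} Z.-X. He, \emph{The Euler--Lagrange equation and heat flow for the M\"obius energy}, Comm. Pure Appl. Math. \textbf{53} (2000), 399--431.
\bibitem[JS89]{js} I.~Johnstone and D.~Siegmund, \emph{On Hotelling's formula for the volume of tubes and Naiman's inequality}, Ann. Statist. \textbf{17} (1989), 184--194.
\bibitem[Jon90]{jo} P.~W. Jones, \emph{Rectifiable sets and the traveling salesman problem}, Invent. Math. \textbf{102} (1990), 1--15.
\bibitem[KM24]{km} S.~R.~C. Kushtagi and S.~E. McKeown, \emph{Volume renormalization of higher-codimension singular Yamabe spaces}, arXiv:2408.01882.
\bibitem[LN74]{ln} C.~Loewner and L.~Nirenberg, \emph{Partial differential equations invariant under conformal or projective transformations}, Contributions to Analysis, Academic Press, 1974, pp.~245--272.
\bibitem[MW26]{mw} D.~Martino and Y.~Wang, \emph{Comparing the M\"obius and the Loewner energy of a Jordan curve}, arXiv:2611.41436.
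\bibitem[Maz91]{maz} R.~Mazzeo, \emph{Regularity for the singular Yamabe problem}, Indiana Univ. Math. J. \textbf{40} (1991), 1277--1299.
\bibitem[O'H91]{oh} J.~O'Hara, \emph{Energy of a knot}, Topology \textbf{30} (1991), 241--247.
\bibitem[PW61]{pw} L.~E. Payne and H.~F. Weinberger, \emph{Some isoperimetric inequalities for membrane frequencies and torsional rigidity}, J. Math. Anal. Appl. \textbf{2} (1961), 210--216.
\bibitem[\v{S}ne74]{sn} I.~Ya. \v{S}ne\u{\i}berg, \emph{Spectral properties of linear operators in interpolation families of Banach spaces}, Mat. Issled. \textbf{9} (1974), 214--229.
\bibitem[Ste22]{st} D.~Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. \textbf{122} (2022), 259--269.
\end{thebibliography}
\end{document}
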